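\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\bk}{\mathbf k}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Counting rational curves beyond Bogomolov's bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Surface of general type, rational curve, canonical degree, web,
Bogomolov--Sommese vanishing}
\subjclass[2020]{Primary: 14J29; Secondary: 14N25}

\begin{abstract}
We show that a minimal complex surface of general type with
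$5c_1^2\ge3c_2$ contains $O(K^2)$ rational and elliptic curves, of total
canonical degree $O(K^2)$. Curves of all degrees and with arbitrary
singularities are counted together. The constants are absolute and explicit,
and the order of growth is optimal. The bound on the total degree extends to
all curves whose genus is small compared to their canonical degree. The
effective theorems of Lu--Miyaoka, Langer, and Miyaoka on singular curves
require $c_1^2>c_2$, which no smooth surface of general type in~$\PP^3$
satisfies; our range includes every smooth surface of degree at least~$12$.
\end{abstract}

\maketitle

\section{Introduction}\label{S.intro}

How many rational curves can an algebraic surface contain? The question
starts with the $27$ lines of Cayley and Salmon and with Segre's
estimate~\cite{Segre} for the number of lines on a smooth surface of
degree~$d$ in~$\PP^3$, which Bauer and Rams~\cite{BR} improved to
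$11d^2-30d+18$. Most of the subsequent work fixes the degree of the curves:
see \cite{BS,CHM} for lines in~$\PP^3$, and \cite{Degtyarev,DIS} and the
references there for lines and conics on polarized $K3$-surfaces.
On a surface of general type, one can ask for more, namely for a single bound,
in terms of the Chern numbers, on the rational curves of \emph{all} degrees.

Bogomolov~\cite{Bogomolov:curves} proved that there are finitely many such
curves if $c_1^2>c_2$. His theorem was made effective by
Lu--Miyaoka~\cite{LM}, Langer~\cite{Langer}, and finally
Miyaoka~\cite{Miyaoka:orbi}, who bounded the canonical degree of any curve in
terms of its geometric genus. Miyaoka's constants have $c_1^2-c_2$ in the
denominator. For $c_1^2\le c_2$, these methods give bounds which depend on
the singularities of the curve. Finiteness on an arbitrary surface of general
type, as well as degree bounds that are uniform in algebraic families, are
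treated in the recent preprints \cite{Entire,SMT}; see also~\cite{XZ}. To our
knowledge, they give no estimate explicit in the Chern numbers, and we do not
use them.

In this paper, we find the exact order of growth of the maximal number of
rational curves in a range that extends well past Bogomolov's.

\begin{convention}
Throughout, $X$ is a smooth minimal complex projective surface of general
type, $K$ is its canonical class, and $c_1^2=K^2$, $c_2$ are its Chern
numbers. A \emph{curve} $C\subset X$ is reduced and irreducible, with no
restriction on its singularities. Its \emph{genus} $g(C)$ is the genus of the
normalization, and $C$ is \emph{rational} or \emph{elliptic} if $g(C)=0$
or~$1$, respectively.
\end{convention}

\begin{theorem}[see \S\ref{proof.main}]\label{th.main}
Assume that $5c_1^2\ge3c_2$. Then $X$ contains at most $210\,000\,K^2$
rational and elliptic curves, and
\[
\sum_{g(C)\le1}K\cdot C\le210\,000\,K^2.
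\]
\end{theorem}

By Noether's formula, the hypothesis reads $K^2\ge\frac92\chi(\cO_X)$, whereas
Bogomolov's is $K^2>6\chi(\cO_X)$. Both estimates are optimal up to the
constant. Indeed, for $d\ge12$, the $3d^2$ lines on the Fermat surface have
total canonical degree greater than $3K^2$, and the minimal resolutions of
Chmutov's nodal surfaces~\cite{Chmutov} contain $(\frac5{12}+o(1))K^2$
rational curves as $d\to\infty$.

The next theorem lets the genus grow with the degree. It also shows that the
constant drops quickly as one moves away from the line $5c_1^2=3c_2$.

\begin{theorem}[see \S\ref{proof.genus}]\label{th.genus}
Let $(\gamma,\varepsilon,B)$ be one of the triples
\[
\bigl(\tfrac53,\tfrac1{1000},209\,900\bigr),\qquad
\bigl(\tfrac32,\tfrac1{100},850\bigr),\qquad
\bigl(\tfrac{11}{10},\tfrac1{100},39\bigr),
\]
and assume that $c_2\le\gamma K^2$. Then $\sum K\cdot C\le BK^2$, where the
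sum runs over all curves $C\subset X$ with
$2g(C)-2\le\varepsilon\,K\cdot C$.
\end{theorem}

In particular, if $5c_1^2\ge3c_2$, then \emph{every} curve on~$X$ satisfies
\[
K\cdot C\le\max\bigl\{2000\,(g(C)-1),\ 210\,000\,K^2\bigr\}.
\]

Both theorems come from a criterion which has no hypothesis on the Chern
numbers. For a rational number $c>0$, put
\[
\vol(c):=\limsup_{a\to\infty}\frac6{a^3}\,
 h^0\bigl(X,\Sym^a\Omega_X\otimes\cO_X(acK)\bigr),
\]
where $a$ is sufficiently divisible.

\begin{theorem}[see \S\ref{proof.criterion}]\label{th.criterion}
Let $c\in(0,1]$ be rational, and let $\varepsilon\in[0,\frac12]$,
$\mu\in(0,\frac12]$, and $v\le\vol(c)$ be real numbers such that
\begin{gather}
25\mu^2\le c+\varepsilon+2\mu,\label{eq.small}\\
(1-\varepsilon)^2v>(c_2+cK^2)(c+\varepsilon+2\mu)(3c+3\varepsilon+2\mu).
\label{eq.criterion}
\end{gather}
Then the curves $C\subset X$ with $2g(C)-2\le\varepsilon\,K\cdot C$ satisfy
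\begin{equation}\label{eq.bound}
\sum K\cdot C\le\frac{v}{\mu^2(3c+3\varepsilon+2\mu)}.
\end{equation}
\end{theorem}

The proof has two classical ingredients, both due to Bogomolov: symmetric
differentials obtained from the Riemann--Roch theorem
\cite{Bogomolov:curves}, and the absence of big invertible subsheaves
of~$\Omega$, applied on a branched covering as in
\cite{Bogomolov:tensors,Miyaoka:Chern}. For $c_1^2\le c_2$, there may be no
holomorphic symmetric differentials. We therefore allow poles and, as in the
polynomial method of incidence geometry (cf.~\cite{GK}), \emph{force} the
differential to vanish to high order along the tangent directions of the
given curves. Each curve costs a number of linear conditions and, in return,
adds a definite amount to the square of the logarithmic conormal bundle of the
resulting web. Both quantities are proportional to $K\cdot C$, and
\eqref{eq.criterion} compares the two factors. The intersection points of
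the curves, whose number may be quadratic in the degree, never enter the
estimate.

Our constants are not meant to be sharp. More importantly, we do not reach all
surfaces of general type: with the Riemann--Roch estimate of $\vol(c)$, the
method stops near $c_2=1.68\,c_1^2$, see Remark~\ref{rem.limit}. We expect that
this restriction is an artifact of the proof.

\begin{conjecture}
Theorem~\ref{th.main} holds, with some absolute constant, for all minimal
surfaces of general type.
\end{conjecture}

\subsection{Digression: complete intersections}
For projective surfaces, we obtain a bound of the same order as Segre's, but
for all rational and elliptic curves at once.

\begin{corollary}[see \S\ref{proof.ci}]\label{cor.ci}
Let $X$ be a smooth complete intersection surface with
$\cO_X(K)=\cO_X(\kappa)$. The union of all rational and elliptic curves on~$X$
has degree at most $B\kappa\deg X$, where $B=209\,900$ if $\kappa\ge8$,
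$B=850$ if $\kappa\ge10$, and $B=39$ if $\kappa\ge42$.
\end{corollary}

For example, a smooth surface of degree $d\ge46$ in~$\PP^3$ contains at most
$39d(d-4)/\delta$ rational curves of degree at least~$\delta$; in particular,
it has fewer than $20d^2$ irreducible conics. No genericity is assumed.

\subsection{Contents of the paper}
In \S\ref{S.webs}, we lift curves to the projectivized tangent bundle and
construct a divisor that has high multiplicity along the lifts. In
\S\ref{S.mult}, we prove an inequality in the opposite direction, which limits
the multiplicities of any effective divisor, see Theorem~\ref{th.mult}. The
two are compared in \S\ref{S.proofs}, where the statements of the introduction
are proved.

\section{Webs tangent to given curves}\label{S.webs}

This section fixes the notation (\S\ref{s.prelim}), introduces the lift of a
curve (\S\ref{s.lifts}), and counts the conditions that it imposes on a linear
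system (\S\ref{s.interpolation}).

\subsection{Preliminaries}\label{s.prelim}
We use the following well-known facts.
\begin{enumerate}
\item\label{i.BS}
(Bogomolov--Sommese, see \cite[Corollary~6.9]{EV}.) If $Y$ is a smooth
projective surface and $\Delta\subset Y$ is a simple normal crossing divisor,
then no invertible subsheaf of $\Omega_Y(\log\Delta)$ is big.
\item\label{i.vanishing}
(Bogomolov~\cite{Bogomolov:tensors}.) For integers $a>0$ and $b<a/2$, the
bundle $\Sym^aT_X\otimes\cO_X(bK)$ has no nonzero sections.
\item\label{i.4K}
(See \cite[Chapter~VII]{BHPV}.) The system $|4K|$ is base point free, $c_2>0$,
and the curves with $K\cdot C=0$ are smooth rational $(-2)$-curves.
\item\label{i.nodal}
(Miyaoka~\cite{Miyaoka:quotient}.) The number of $(-2)$-curves on~$X$ is at
most $c_2-\frac13K^2$.
\end{enumerate}

Let $\pi\colon F\to X$ be the $\PP^1$-bundle of tangent directions, with the
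tautological subbundle $\cO_F(-1)\subset\pi^*T_X$. We keep the same letter for
a class or bundle and its pull-backs. There is an exact sequence
\[
0\to\cN\to\pi^*\Omega_X\to\cO_F(1)\to0 .
\]
Put $\xi:=c_1(\cO_F(1))$ and $N:=c_1(\cN)=K-\xi$. Then
$c_1(\Omega_{F/X})=K-2\xi$, and $N\xi$ is numerically $c_2$ times a fiber.
Since $NK-N^2=N\xi$ and $c_2>0$, we have
\begin{equation}\label{eq.NK}
N\cdot K\cdot S\ge N^2\cdot S\quad\text{for any effective divisor $S$}.
\end{equation}
For the class $L:=\xi+cK$, the relation $\xi^2=\xi K-c_2$ gives
\begin{equation}\label{eq.L}
L^3=(1+3c+3c^2)K^2-c_2,\qquad -N^2\cdot L=c_2+cK^2.
\end{equation}
The sections of $aL$ are those of $\Sym^a\Omega_X\otimes\cO_X(acK)$. Their
divisors are multivalued direction fields, or \emph{webs}, on~$X$.

\begin{lemma}\label{lem.volume}
One has $\vol(c)\ge(1+3c+3c^2)K^2-c_2$.
\end{lemma}

\begin{proof}
We have $\chi(F,aL)=\frac16a^3L^3+O(a^2)$. The group $H^2(F,aL)$ is dual to
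$H^0\bigl(X,\Sym^aT_X\otimes\cO_X((1-ac)K)\bigr)$, which vanishes for large~$a$
by fact~\eqref{i.vanishing}. Hence, $h^0(F,aL)\ge\chi(F,aL)$.
\end{proof}

The composition $\theta\colon\cN\to\pi^*\Omega_X\to\Omega_F$ is the
\emph{contact form}. If $(x,y)$ are local coordinates on~$X$ and $p$ is the
slope of a direction, then $\theta=dy-p\,dx$. Since
$\theta\wedge d\theta\ne0$, the form $\theta$ does not restrict to zero on any
surface in~$F$.

\subsection{The lift of a curve}\label{s.lifts}
Let $C\subset X$ be a curve of genus~$g$, and let $\nu\colon\tilde C\to X$ be
its normalization. The tangent directions define a morphism
$\lambda\colon\tilde C\to F$ with $\lambda^*\theta=0$. Its image $\Lambda$ is
the \emph{lift} of~$C$. We associate with~$C$ the numbers
\[
k:=K\cdot\Lambda=K\cdot C,\qquad e:=\xi\cdot\Lambda .
\]

\begin{lemma}\label{lem.e}
If $k>0$, then $-8k\le e\le2g-2$.
\end{lemma}

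\begin{proof}
The bundle $\lambda^*\cO_F(-1)$ is the saturation of $T_{\tilde C}$ in
$\nu^*T_X$. Thus, $e=2g-2-r$, where $r\ge0$ is the degree of the zero divisor
of~$d\nu$. A general pencil in $|4K|$ has no base points on~$C$. It defines a
map $\tilde C\to\PP^1$ of degree $4k$ whose ramification divisor contains the
zero divisor of~$d\nu$. By the Riemann--Hurwitz formula, $r\le2g-2+8k$.
\end{proof}

\subsection{Interpolation}\label{s.interpolation}
From now on, $C_1,\ldots,C_n$ are distinct curves of positive canonical degree.
We write $\Lambda_i$, $k_i$, $e_i$ for their lifts and invariants, and put
$\bk:=\sum k_i$. The multiplicity $\mult_{\Lambda_i}S$ of a divisor~$S$ is
taken at the generic point of~$\Lambda_i$.

\begin{lemma}\label{lem.interpolation}
Let $\varepsilon\ge0$, and assume that $e_i\le\varepsilon k_i$ for all~$i$.
If a rational number $\mu\in(0,\frac12]$ satisfies
\[
\mu^2(3c+3\varepsilon+2\mu)\,\bk<\vol(c),
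\]
then, for some $a>0$, there is a divisor $S\in|aL|$ with
$\mult_{\Lambda_i}S\ge a\mu$ for all~$i$.
\end{lemma}

\begin{proof}
Take $a$ such that $ac$ and $a\mu$ are integers, and consider one of the
curves. The kernel $\cK$ of $\lambda^*\Omega_F\to\Omega_{\tilde C}$ is a
subbundle of rank~$2$. Its intersection with $\nu^*\Omega_X$ is the subbundle
$\lambda^*\cN$, which has degree $k-e$. The quotient $\cK/\lambda^*\cN$ embeds
into $\lambda^*\Omega_{F/X}$, so its degree is at most $k-2e$.

Let $V_j\subset H^0(F,aL)$ consist of the sections of multiplicity at least~$j$
along~$\Lambda$. Such a section has multiplicity at least~$j$ at every point
of~$\Lambda$. Hence, its $j$-jet pulls back to a section of
$\lambda^*\bigl(\Sym^j\Omega_F\otimes\cO_F(aL)\bigr)$. This section lies in
the subbundle $\Sym^j\cK\otimes\lambda^*\cO_F(aL)$ at the generic point, and
therefore everywhere. We obtain an injection
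\[
V_j/V_{j+1}\hookrightarrow
 H^0\bigl(\tilde C,\Sym^j\cK\otimes\lambda^*\cO_F(aL)\bigr).
\]
The last bundle is filtered by $j+1$ line bundles, indexed by $l=0,\ldots,j$,
of degrees at most
\[
a(e+ck)+(j-l)(k-e)+l(k-2e)=(a-j-l)e+(ac+j)k.
\]
If $j<a\mu$, then $0\le a-j-l\le a$, so these degrees do not exceed
$(ac+a\varepsilon+j)k$. It follows that the codimension of $V_{a\mu}$ is at
most
\[
\sum_{j<a\mu}(j+1)\bigl((ac+a\varepsilon+j)k+1\bigr)
 =\frac{a^3}6\,\mu^2(3c+3\varepsilon+2\mu)\,k+O(a^2).
\]
For a suitable large~$a$, the sum of these numbers over all the curves is less
than $h^0(F,aL)$.
\end{proof}

\section{Multiplicities of a web}\label{S.mult}

In this section, we assume that $e_i\le k_i/2$ for all~$i$, and we fix rational
\emph{weights} $w_i\in(0,1]$. For an effective divisor $S\subset F$ with
multiplicities $m_i:=\mult_{\Lambda_i}S$, put
\begin{align*}
M(S)&:=\sum_iw_im_i\bigl(k_i-\max\{e_i,0\}\bigr),\\
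P(S)&:=\sum_iw_i^2\bigl(S\cdot\Lambda_i+m_i(2k_i-3e_i)\bigr).
\end{align*}
Both expressions are additive in~$S$, and $M(S)\ge0$. The next statement, the
key to the paper, is proved in \S\ref{proof.mult}.

\begin{theorem}\label{th.mult}
For every effective divisor $S\subset F$ and every $s\in[0,\frac12]$, one has
\[
2sM(S)-s^2P(S)\le-N^2\cdot S.
\]
\end{theorem}

If the lifts are smooth and disjoint, this is a computation on the blow-up
of~$F$ along them. The next two subsections show that cusps and tangencies do
no harm.

\subsection{Removing the cusps}\label{s.cusps}
Let $D:=\bigcup C_i$, and let $q$ be a common multiple of the multiplicities of
all local branches of~$D$. For a sufficiently ample class~$A$, Bertini's theorem
gives a smooth curve $R\in|qA|$ which passes through all singular points of~$D$
and is not tangent to any branch of~$D$. Let $X'\to X$ be the cyclic covering
of degree~$q$ branched along~$R$, and put $F':=F\times_XX'$. This is a smooth
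projective threefold. Denote by $\Lambda'\subset F'$ the reduced preimage of
$\bigcup\Lambda_i$.

\begin{lemma}\label{lem.branches}
Each local analytic branch of $\Lambda'$ is smooth. Its ideal has generators
$\eta$, $\varpi$ such that the contact form pulls back to
\begin{equation}\label{eq.theta}
\theta=d\eta-\varpi\,\alpha,
\end{equation}
where $\alpha$ is a holomorphic $1$-form. On the normalization of~$\Lambda'$,
the conormal bundle of the branches is an extension of $\Omega_{F'/X'}$
by~$\cN$.
\end{lemma}

\begin{proof}
Near a point of $R\cap D$, choose coordinates $(x,y)$ such that $R=\{x=0\}$.
A branch of~$D$ of multiplicity~$l$ is given by $x=z^l$, $y=\varphi(z)$, where
$\varphi$ vanishes to order at least~$l$. Its slope
$p=\varphi'(z)/(lz^{l-1})$ is holomorphic in~$z$. The threefold $F'$ has
coordinates $(t,y,p)$ with $x=t^q$. The preimage of the lifted branch is
obtained by the substitutions $z=\zeta t^{q/l}$, $\zeta^l=1$, so it is a union
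of smooth graphs
\[
y=y(t),\quad p=p(t),\qquad\text{where}\quad dy(t)=p(t)\,dx.
\]
Away from~$R$, the curve $D$ is smooth and the covering is unramified, and we
have the same description with $x=t$.

Put $\eta:=y-y(t)$ and $\varpi:=p-p(t)$. Then $\theta=d\eta-\varpi\,dx$. Along
the branch, the conormal bundle is spanned by $d\eta=\theta$, which
generates~$\cN$, and by $d\varpi$, which maps to a generator of
$\Omega_{F'/X'}$.
\end{proof}

Give each component $\Lambda'_j$ of $\Lambda'$ the weight of its image in~$F$.
Define its invariants as $K\cdot\Lambda'_j$ and $\xi\cdot\Lambda'_j$, and define
$M$ and $P$ for divisors on~$F'$ by the same formulas as on~$F$. The covering
is unramified at the generic points of~$\Lambda'$, so it preserves
multiplicities. Thus, pulling $S$ back multiplies each of $M(S)$, $P(S)$, and
$N^2\cdot S$ by~$q$. Inequality~\eqref{eq.NK} also holds on~$F'$, for the same
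reason as on~$F$.

By additivity, it suffices to prove Theorem~\ref{th.mult} for a \emph{prime}
divisor $S\subset F'$. We fix such a divisor for the rest of this section. The
symbols $w_j$, $k_j$, $e_j$, $m_j$ now refer to~$\Lambda'_j$, and we abbreviate
$M:=M(S)$, $P:=P(S)$.

\subsection{Separating the branches}\label{s.branches}
Let $\Gamma=\bigsqcup\Gamma_j$ be the normalization of~$\Lambda'$. By
Lemma~\ref{lem.branches}, the map $\Gamma\to F'$ is an immersion. Pull the
complex structure of~$F'$ back to a $C^\infty$ tubular neighborhood of this
immersion. We obtain a complex threefold~$U$, containing $\Gamma$ as a compact
submanifold, and a local biholomorphism $U\to F'$ extending $\Gamma\to F'$.

Let $f\colon Y\to S\subset F'$ be a projective resolution, and put
$Y_U:=Y\times_{F'}U$. The projection $u\colon Y_U\to Y$ is a local
biholomorphism, and the projection $f_U\colon Y_U\to U$ is proper. After blowing
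up finitely many points of~$Y$, we may assume that
\begin{itemize}
\item
the ideal of $\Gamma_j$ generates an invertible ideal $\cO(-Z_j)$ on~$Y_U$, and
\item
$f^{-1}(\Lambda')$ lies in a simple normal crossing divisor $\Delta\subset Y$.
\end{itemize}
The effective divisors $Z_j$ are compact and pairwise disjoint. Put
$Z:=\sum w_jZ_j$.

\begin{lemma}\label{lem.Z}
One has $N\cdot Z\ge M$, $K\cdot Z\ge M$, and $Z^2=-P\le0$.
\end{lemma}

\begin{proof}
Blow up $U$ along~$\Gamma$. The exceptional divisor $E_j$ is the ruled surface
associated with the conormal bundle $\cK_j$ of~$\Gamma_j$. By
Lemma~\ref{lem.branches}, this bundle is an extension of line bundles of degrees
$k_j-2e_j\ge0$ and $k_j-e_j\ge0$. Hence, the class $h_j:=-E_j|_{E_j}$ is nef,
and $h_j^2=\deg\cK_j=2k_j-3e_j$.

The map $f_U$ lifts to a proper bimeromorphic map onto the strict transform of
the preimage of~$S$, and $Z_j$ is the pull-back of~$E_j$. By the projection
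formula, $Z_j$ pushes forward to an effective divisor on~$E_j$ of class
$S|_{E_j}+m_jh_j$, where $S|_{E_j}$ is pulled back from~$\Gamma_j$. Therefore,
\begin{gather*}
N\cdot Z_j=m_j(k_j-e_j),\qquad K\cdot Z_j=m_jk_j,\\
-Z_j^2=h_j\cdot(S|_{E_j}+m_jh_j)=S\cdot\Lambda_j'+m_j(2k_j-3e_j)\ge0.
\end{gather*}
It remains to sum with the weights.
\end{proof}

We now move $Z$ to the projective surface~$Y$. Where several branches meet, we
take the maximum of their contributions rather than the sum.

Let $G\subset f^{-1}(\Lambda')$ be a prime divisor. If $f(G)$ is a curve, then
exactly one component of~$Z$ lies over~$G$. If $f(G)$ is a point, then there is
one such component for each branch of~$\Lambda'$ at that point. In either case,
each of these components maps onto~$G$ with degree~$1$. Choose one of them,
$\tilde G$, whose coefficient in~$Z$ is maximal. Let $\tilde Z$ be the part
of~$Z$ supported on the chosen components, and put
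\[
\Theta:=u_*\tilde Z .
\]
This is an effective $\mathbb Q$-divisor on~$Y$.

\begin{lemma}\label{lem.Theta}
One has $N\cdot\Theta\ge M$, $K\cdot\Theta\ge M$, and $\Theta^2\ge-P$.
\end{lemma}

\begin{proof}
The divisor $W:=Z-\tilde Z$ is effective, and $f_U$ contracts all its
components. Thus, $N\cdot W=K\cdot W=0$, and the first two inequalities follow
from Lemma~\ref{lem.Z}. Near a fiber of~$f_U$, each sheaf $\cO(-Z_j)$ is
generated by functions pulled back from~$U$. Hence, $Z\cdot W\le0$.

By the choice of the components~$\tilde G$, the divisor $u^*\Theta-Z$ is
effective and has no component in common with the compact divisor~$\tilde Z$.
Therefore,
\[
\Theta^2=\tilde Z\cdot u^*\Theta\ge\tilde Z\cdot Z=Z^2-W\cdot Z\ge Z^2=-P.
\qedhere
\]
\end{proof}

\begin{lemma}\label{lem.not.big}
For $0\le t\le1$, the class $N+t\Theta$ on~$Y$ is not big.
\end{lemma}

\begin{proof}
The image of $Y$ in~$F$ is a surface, so $\theta$ induces a nonzero homomorphism
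$f^*\cN\to\Omega_Y(\log\Delta)$. Let $G$ be a component of~$\Theta$, and suppose
that $\tilde G$ occurs in~$Z_j$ with coefficient~$z$. The coefficient of~$G$
in~$\Theta$ is then $w_jz\le z$.

A general point of $\tilde G$ singles out a branch of~$\Lambda'$. The generators
$\eta$, $\varpi$ of the ideal of this branch vanish to order at least~$z$
along~$G$. Since $G\subset\Delta$, both $d\eta$ and $\varpi\alpha$ are, near a
general point of~$G$, sections of $\Omega_Y(\log\Delta)(-zG)$.
By~\eqref{eq.theta}, so is~$\theta$. This holds for every~$G$, and we obtain an
embedding
\[
f^*\cN\otimes\cO_Y\bigl(\lceil\Theta\rceil\bigr)
 \hookrightarrow\Omega_Y(\log\Delta).
\]
By fact~\eqref{i.BS} in \S\ref{s.prelim}, the class $N+\lceil\Theta\rceil$ is
not big. Since $\lceil\Theta\rceil-t\Theta$ is effective, neither is
$N+t\Theta$.
\end{proof}

\subsection{Proof of Theorem~\ref{th.mult}}\label{proof.mult}
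Let $t\in[0,1]$ be rational, and put $T:=N+t\Theta$. By Lemma~\ref{lem.Theta}
and~\eqref{eq.NK},
\[
T^2\ge N^2\cdot S+2tM-t^2P,\qquad T\cdot K\ge N^2\cdot S+tM .
\]
The class $K$ is nef on~$Y$. If both numbers were positive, $T$ would be big by
the Riemann--Roch theorem, contrary to Lemma~\ref{lem.not.big}. Thus,
\[
-N^2\cdot S\ge\min\{tM,\ 2tM-t^2P\}.
\]
Recall that $M\ge0$, and that $P\ge0$ by Lemma~\ref{lem.Z}. If $P>M$, we take
$t=M/P$ and get
\[
-N^2\cdot S\ge M^2/P\ge2sM-s^2P.
\]
If $P\le M$, we take $t=1$ and get $-N^2\cdot S\ge M\ge2sM-s^2P$, since
$s\le\frac12$.
\qed

\section{Curves of small genus}\label{S.proofs}

We now apply Theorem~\ref{th.mult} to the web given by
Lemma~\ref{lem.interpolation} and deduce the results stated in
\S\ref{S.intro}.

\subsection{Proof of Theorem~\ref{th.criterion}}\label{proof.criterion}
Suppose that \eqref{eq.bound} fails. Then it already fails for finitely many
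curves $C_1,\ldots,C_n$ with $k_i>0$. By Lemma~\ref{lem.e},
\begin{equation}\label{eq.range}
-8k_i\le e_i\le\varepsilon k_i .
\end{equation}
We have $v>0$ by~\eqref{eq.criterion}, so there is a real number
$\mu_0\in(0,\mu)$ such that
\begin{equation}\label{eq.mu0}
\mu_0^2(3c+3\varepsilon+2\mu_0)\,\bk=v .
\end{equation}
Pick a rational number $\rho\in(0,\mu_0)$ and put $b:=c+\varepsilon+2\rho$.
Inequality~\eqref{eq.small} holds at~$0$ and at~$\mu$; by convexity,
$25\rho^2\le b$.

Lemma~\ref{lem.interpolation} gives a divisor $S\in|aL|$ with multiplicities
$m_i\ge a\rho$. We choose the weights $w_i:=a\rho/m_i\in(0,1]$. Then
\[
M(S)\ge a\rho(1-\varepsilon)\,\bk .
\]
With the index omitted, the contribution of one curve to $P(S)/a$ is
\[
w^2(e+ck)+w\rho(2k-3e).
\]
This expression is affine in~$e$, so it suffices to bound it at the two ends of
the range~\eqref{eq.range}. For $e=\varepsilon k$, it is at most $bk$. For
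$e=-8k$, it equals
\[
\bigl(26w\rho-(8-c)w^2\bigr)k\le\frac{169\rho^2}{8-c}\,k\le25\rho^2k\le bk,
\]
where we use $c\le1$. Hence, $P(S)\le ab\,\bk$.

Apply Theorem~\ref{th.mult} with $s:=\rho(1-\varepsilon)/b\le\frac12$. In view
of~\eqref{eq.L}, after dividing by~$a$ we obtain
\[
\frac{(1-\varepsilon)^2\rho^2\,\bk}{c+\varepsilon+2\rho}\le c_2+cK^2 .
\]
Now let $\rho\to\mu_0$ and use~\eqref{eq.mu0}:
\[
(1-\varepsilon)^2v\le
 (c_2+cK^2)(c+\varepsilon+2\mu_0)(3c+3\varepsilon+2\mu_0).
\]
Since $\mu_0<\mu$, this contradicts~\eqref{eq.criterion}.
\qed

\subsection{Proof of Theorem~\ref{th.genus}}\label{proof.genus}
By Lemma~\ref{lem.volume}, we may take
\[
v:=(1-\gamma+3c+3c^2)K^2
\]
in Theorem~\ref{th.criterion}. Moreover, it suffices to
verify~\eqref{eq.criterion} with $c_2$ replaced by $\gamma K^2$. The parameters
are listed in Table~\ref{tab.parameters}, and \eqref{eq.small} holds in each
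row. The last three columns show the two sides of~\eqref{eq.criterion} and the
right-hand side of~\eqref{eq.bound}, all divided by~$K^2$.
\qed

\begin{table}[ht]
\caption{Parameters in the proof of Theorem~\ref{th.genus}}
\label{tab.parameters}
\centering
$\begin{array}{cccccccc}
\hline
\gamma&\varepsilon&c&\mu&v/K^2&\text{left}&\text{right}&\text{bound}\\
\hline
5/3&1/1000&2/5&1/500&76/75&>1.0113&<1.0103&<209\,900\\
3/2&1/100&1/3&3/100&5/6&>0.816&<0.807&<850\\
11/10&1/100&1/4&1/7&67/80&>0.820&<0.786&<39\\
\hline
\end{array}$
\end{table}

\begin{remark}\label{rem.limit}
Letting $\varepsilon$ and $\mu$ tend to zero, we see that the same proof gives a
bound linear in~$K^2$ whenever
\[
\gamma<1+\max_{0<c\le1}\frac{3c(1-c^2)}{1+3c^2}=1.68\ldots
\]
Beyond this value, Theorem~\ref{th.criterion} applies only to surfaces with
more twisted symmetric differentials than Lemma~\ref{lem.volume} guarantees.
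For instance, it applies with small $c$, $\varepsilon$, $\mu$ whenever
$\Omega_X$ is big.
\end{remark}

\subsection{Proof of Theorem~\ref{th.main}}\label{proof.main}
Every rational or elliptic curve satisfies $2g(C)-2\le\varepsilon\,K\cdot C$.
By Theorem~\ref{th.genus}, the total canonical degree of these curves is at most
$209\,900\,K^2$. This number also bounds the count of those with
$K\cdot C>0$. The remaining ones are $(-2)$-curves, and there are at most
$c_2-\frac13K^2\le\frac43K^2$ of them, by facts~\eqref{i.4K}
and~\eqref{i.nodal} in \S\ref{s.prelim}.
\qed

\subsection{Proof of Corollary~\ref{cor.ci}}\label{proof.ci}
Let $X\subset\PP^{r+2}$ have multidegree $(d_1,\ldots,d_r)$. Then
$\sum(d_i-1)=\kappa+3$ and $K^2=\kappa^2\deg X$, and
\[
2c_2-K^2=\Bigl(\sum(d_i^2-1)-3\Bigr)\deg X
 \le\bigl((\kappa+4)^2-4\bigr)\deg X .
\]
Thus, $c_2/K^2\le1+(4\kappa+6)/\kappa^2$. This is less than $\frac53$,
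$\frac32$, and $\frac{11}{10}$ for $\kappa\ge8$, $10$, and $42$, respectively.
Since $K\cdot C=\kappa\deg C$, the statement follows from
Theorem~\ref{th.genus}.
\qed

\end{document}
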